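\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cond}[theorem]{Condition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Old}{\mathrm{Old}}
\newcommand{\Tabs}{T_{\mathrm{abs}}}
\newcommand{\vep}{\varepsilon}
\newcommand{\e}{\mathrm{e}}

\begin{document}
\title{The evolving voter model on sparse random graphs:\\
a dichotomy for every mean degree above two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the rewire-to-random evolving voter model on a sparse random graph with $n$ vertices and mean degree $L$. At each step an edge joining opposite opinions is rewired with probability $\alpha$, and otherwise one of its endpoints copies the other. Durrett et al.~\cite{D} conjectured, from simulations at $L=4$, that the process stops after order $n$ steps when $\alpha$ is large and after order $n^2$ steps when $\alpha$ is small. Basu and Sly~\cite{BS} proved an analogue for dense graphs. We prove that, starting from balanced opinions, both regimes occur for every fixed $L>2$. In the slow regime the ancestral lines of the voters behave on short time scales as on a static graph, while the rewired edges act as uniform resets that keep the large components connected. A contraction argument then shows that the small components cannot drain either opinion from the large ones.
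\end{abstract}

\section{Introduction}

\subsection{Background}

This paper is about the time it takes for a voter model that rewires its own graph to come to rest. Such models were introduced by Holme and Newman~\cite{HN}. The two-opinion version considered here is due to Durrett et al.~\cite{D}, who conjectured a phase transition on sparse Erd\H{o}s--R\'enyi graphs. For a large rewiring probability the graph should split along the initial opinions within order $n$ steps (\emph{rapid fission}). For a small one, disagreement should last for order $n^2$ steps (\emph{prolonged persistence}). Basu and Sly~\cite{BS} established both phases on the dense graph $G(n,1/2)$, with a voting probability of order $1/n$. Basak, Durrett and Zhang~\cite{BDZ} extended rapid fission to mean degree $n^a$, $0<a<1$. For bounded mean degree there are non-rigorous approximations (see Chodrow and Mucha~\cite{CM}), but we know of no proof of prolonged persistence in the literature.

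Our main result (Theorem~\ref{main} below) gives both phases for every fixed mean degree $L>2$. At such degrees the graph is far from homogeneous. A positive fraction of the vertices lies in small trees, where opinions are frozen, and the dynamics itself decides which trees break off. Moreover, the law of the graph at later times is unknown.

We start from the idea that Avena, G\"ulda\c{s}, van der Hofstad and den Hollander~\cite{AGHH} used to find the mixing time of a random walk on a dynamic configuration model. Until the walk meets a rewired edge it is a walk on a static graph, and crossing a rewired edge resets it to a uniform position. In \cite{AGHH} the rewiring does not depend on the walk. We apply the two halves of this idea to the ancestral lines of the voter model, for which the rewiring is adaptive.

Section~\ref{Model} describes the dynamics, Section~\ref{Dich} contains the theorem, and Section~\ref{Disc} comments on its scope and on the sources of the proof. The symbols $O$, $o$, $\Omega$, $\omega$, $\Theta$ refer to $n\to\infty$, and \emph{whp} means with probability tending to $1$.

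\subsection{Model}\label{Model}

A state consists of a simple graph $G$ on $V=[n]$ with $m$ edges and opinions $\xi\in\{-1,1\}^V$. An edge is \emph{discordant} if its endpoints disagree. Fix $\alpha\in(0,1)$. In one step we pick a uniform discordant edge, with a uniform orientation $(x,y)$, and do the following.
\begin{enumerate}
\item With probability $1-\alpha$, vertex $x$ \emph{copies} the opinion of $y$.
\item With probability $\alpha$, the edge $xy$ is \emph{rewired} to $xz$, where $z$ is uniform among the vertices that are neither equal nor adjacent to $x$. We call $x$ the \emph{pivot} and $z$ the \emph{target}. If there is no such $z$, nothing happens.
\end{enumerate}
Let $\Tabs$ be the number of steps until no discordant edge is left.

We write $D$ for the number of discordant edges and $d(x)$ for the number of those at $x$. For $S\subset V$, let $\vol(S)=\sum_{x\in S}\deg(x)$ and let $e(S)$ be the number of edges inside $S$. With $V_j$ the set of vertices in components of size $j$, put
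\begin{equation}
M=\frac1n\sum_{x\in V}\xi(x),\qquad \rho_j=\frac{|V_j|}{n},\qquad B_j=\frac1n\sum_{x\in V_j}\xi(x).
\end{equation}
The two orientations of a discordant edge have opposite effects on the sum of the opinions in its component. Hence copying has zero drift on $M$ and on each $B_j$.

\subsection{A dichotomy}\label{Dich}

\subsubsection{Regularity conditions}

\begin{definition}[{\bf Robust connectivity}]
A graph is \emph{$(\eta,J,\vep)$-connected} if, whenever at most $\vep n$ edges join $A\subset V$ to $A^c$, one of the sets $A$, $A^c$ contains at most $\eta n$ vertices that lie in components of size larger than $J$.
\end{definition}

Adding or deleting one edge changes the set of vertices in components of size larger than $J$ by at most $2J$ vertices. So changing $\vep'n\le\vep n/2$ edges turns an $(\eta,J,\vep)$-connected graph into an $(\eta+2J\vep',J,\vep/2)$-connected one. We call this \emph{stability}.

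\begin{cond}[{\bf Regularity of the initial state}]\label{cond}
As $n\to\infty$:
\begin{itemize}
\item[{\rm(R1)}] $2m/n\to L$, and $\sum_x\deg(x)^2\le C_0n$ for some constant $C_0$.
\item[{\rm(R2)}] For every $R$ there are $o(n)$ cycles of length at most $R$.
\item[{\rm(R3)}] For every $\eta>0$ there are $J$ and $\vep>0$ such that the graph is $(\eta,J,\vep)$-connected for large $n$.
\item[{\rm(R4)}] $M\to0$, and $B_j\to0$ for every $j$.
\end{itemize}
\end{cond}

For $G(n,L/n)$ with independent fair opinions these conditions hold in probability, with constants that depend only on $L$. Only (R3) needs comment. Let $\varrho n$ be the asymptotic size of the giant component. By \cite[Theorem 3.9]{BJR}, for every $\eta>0$ there is an $\vep>0$ such that whp the deletion of any $\vep n$ edges leaves a component of size at least $(\varrho-\eta)n$. For large $J$, whp at most $(\varrho+\eta)n$ vertices lie in components larger than $J$. Together these give (R3). Random $L$-regular graphs with $L\ge3$ also qualify, because they are expanders whp.

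\subsubsection{Main theorem}

\begin{theorem}[{\bf Fission and persistence}]\label{main}
Suppose that Condition~{\rm\ref{cond}} holds with $L>2$.
\begin{itemize}
\item[{\rm(1)}] If $\alpha>(2L-2)/(2L-1)$, then $\Tabs/n$ is tight and the final value of $M$ tends to $0$ in probability.
\item[{\rm(2)}] There are $\alpha_0,c,\delta>0$, depending only on the constants in Condition~{\rm\ref{cond}}, such that the following holds for every fixed $\alpha\in(0,\alpha_0)$. Whp, $D\ge cn$ at every step before $|M|$ first reaches $\delta$. Consequently $\Tabs/n^2$ is tight in $(0,\infty)$, and $\E[\Tabs]=\Theta(n^2)$.
\end{itemize}
\end{theorem}

Part (1) is a short supermartingale computation. Part (2) is the main result, and in Section~\ref{Stop} it is reduced to Proposition~\ref{key}. Section~\ref{Ages} controls degrees and cycles, Section~\ref{Static} compares the process with the static voter model, and Section~\ref{Conn} shows that (R3) is preserved. Section~\ref{Proof} combines these results.

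\subsection{Discussion}\label{Disc}

{\bf 1.} Theorem~\ref{main} establishes the two time scales conjectured in \cite{D} for the rewire-to-random model with balanced opinions, including the simulated case $L=4$. It does not show that a single critical value separates them. Our $\alpha_0$ comes from a compactness argument and is not explicit. The range $1<L\le2$ and the rewire-to-same rule of \cite{D} are not covered.

\medskip\noindent
{\bf 2.} The assumption $L>2$ says that there are more edges than a forest can carry. In Lemma~\ref{trees} this excess alone forces ancestral lines to escape from each other, whatever locally tree-like graph the dynamics has produced. The large components may hold fewer than half of the vertices, as far as our estimates can tell. We therefore have to exclude that one opinion ends up entirely in the small trees. This is done in Section~\ref{Proof}, where we find that the trees that break off are on average biased towards the opinion that leads in the large components.

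\medskip\noindent
{\bf 3.} The two halves of the idea from \cite{AGHH} appear in Lemma~\ref{compare}, whose error is quadratic in time like the exponent in the tail of their stopping time, and in Lemma~\ref{connect}, which uses the uniform targets. The comparison with a frozen graph and the bootstrap over stopping times were used in the dense case by Basu and Sly~\cite{BS}, and the proof of part (1) is a variant of their argument for rapid fission. The union bound over clusters in Section~\ref{Conn} is the sprinkling method of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS}. In Section~\ref{Static} we use the last-collision argument of Hutchcroft and Peres~\cite{HP}, Foster's identity for effective resistances, and a count of branch points in the manner of Burton and Keane~\cite{BK}.

\section{Stopping time decomposition}\label{Stop}

We pass to continuous time. Each ordered discordant pair rewires at rate $1$ and copies at rate $\beta=(1-\alpha)/\alpha$. The jump chain is the chain of Section~\ref{Model}. Except in the proof of Theorem~\ref{main}(1), we assume $\beta\ge1$.

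An edge keeps its identity when it is rewired. It has two \emph{ends}, and a rewiring moves one of them to the target. The \emph{age} of an end is the time since it last moved, or since time $0$ if it has not moved. Let $\Old_t(a)$ be the number of ends of age at least $a$ at time $t$. Consider the properties
\begin{itemize}
\item[(A)] $D_t\ge cn$;
\item[(B)] $\Old_t(a)\le\Lambda(a):=2m(a_0/a)^{1/4}$ for all $a\in(0,n^{3/5}]$;
\item[(C)] $\vol_t(S)\le2C_1n(|S|/n)^{1/8}$ for all $S\subset V$.
\end{itemize}
The constant $c$ is fixed in Lemma~\ref{start}, and $a_0,C_1$ in Section~\ref{Ages}. None of them depends on $\beta$. Put
\begin{equation}\label{g0}
g_0=\Big(\frac{L-2}{2C_1}\Big)^8,\qquad\delta=g_0/8.
\end{equation}
Let $\sigma$ be the infimum of the times $t$ at which $t\ge n^2$, or $|M_t|\ge\delta$, or one of (A)--(C) fails. Property (C) has the following consequences.
\begin{itemize}
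\item All degrees are $O(n^{7/8})$, so a target lies in $S$ with probability $|S|/n+o(1)$, and at most $2|S|/n$.
\item For fixed $R$, the number of edges within distance $R$ of a set of at most $\theta n$ vertices is at most $\theta'n$, where $\theta'\to0$ as $\theta\to0$. We say that \emph{small sets have small neighbourhoods}.
\end{itemize}

An estimate holds \emph{with overwhelming probability} (wop) if, for fixed $\beta$, it fails with probability $n^{-\omega(1)}$. All estimates refer to the process stopped at $\sigma$. Jumps occur at rate $O(n)$. By the usual exponential martingale bound, a process that changes by $O(1)$ at each jump satisfies, on any interval of length at most $a\ge1$,
\begin{equation}\label{mart}
\sup|\text{increment}-\text{integrated drift}|\le\sqrt{na}\,\log^2n\qquad\text{wop}.
\end{equation}
It suffices to prove wop estimates at deterministic times. A union bound then covers the grid $n^{-1}\mathbb{Z}\cap[0,n^2]$. Wop there are at most $\log n$ jumps in any interval of length $2/n$, and each estimate below has enough slack to absorb these.

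\begin{lemma}[{\bf Initial period}]\label{start}
There are $c\in(0,(L-2)/8]$ and $t_*>0$, independent of $\beta$, such that whp $D_t\ge cn$ for all $t\le t_*$.
\end{lemma}

\begin{proof}
By (R2), the components of $G_0$ of size at most $J$ carry at most $n+o(n)$ edges. By (R1) and the Cauchy--Schwarz inequality, the other components therefore contain at least $g_1n$ vertices for large $n$, where $g_1>0$ does not depend on $J$. Take $J,\vep$ from (R3) with $\eta=g_1/10$.

Wop at most $3mt_*$ rewirings occur by time $t_*$. Use (R4), \eqref{mart} and stability. If $t_*$ is small, then for all $t\le t_*$ the graph $G_t$ is $(g_1/5,J,\vep/2)$-connected, and each opinion is held by more than $g_1n/5$ vertices in components larger than $J$. Hence $D_t>\vep n/2$. Take $c=\min\{\vep/2,(L-2)/8\}$.
\end{proof}

\begin{proposition}[{\bf Regularity and activity at the stopping time}]\label{key}
Suppose that Condition~{\rm\ref{cond}} holds with $L>2$. The constants $a_0,C_1$ can be chosen such that:
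\begin{itemize}
\item[{\rm(i)}] for every $\beta\ge1$, whp {\rm(B)} and {\rm(C)} hold on $[0,\sigma+1/n]$;
\item[{\rm(ii)}] for every sufficiently large $\beta$, whp $D_\sigma\ge cn$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~{\rm\ref{main}(2)}]
By Proposition~\ref{key}, whp $\sigma=n^2$ or $|M_\sigma|\ge\delta$. At copying steps $nM/2$ performs a simple random walk, and such steps occur at rate $2\beta D\ge2\beta cn$ before $\sigma$. Optional stopping gives $2\beta cn\,\E[\sigma]\le n^2$, so whp $\sigma<n^2$. This proves the first assertion.

It follows that whp $\Tabs$ is at least the exit time of this walk from an interval of length $\delta n$, started near its centre. On the other hand, the walk stays in an interval of length $n$, so Wald's identity gives $(1-\alpha)\E[\Tabs]\le n^2/4$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{main}(1)}]
Suppose that all degrees are at most $n^{3/4}$, and put $Q=\frac12\sum_x\deg(x)^2$. The two orientations of a discordant edge produce a discordant edge with probabilities whose sum is at most $1+o(1)$. So rewiring contributes at most $-D[1-o(1)]$ to the drift of $D$. A rewiring changes $Q$ by $\deg(z)-\deg(y)+1$, so the drift of $Q$ is at most $2D[L+1+o(1)]-\sum_yd(y)\deg(y)$. Copying contributes
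\[
\beta\sum_xd(x)[\deg(x)-2d(x)]\le\beta\sum_xd(x)\deg(x)-4\beta D
\]
to the drift of $D$. Hence the drift of $D+\beta Q$ is at most $-D[1-2\beta(L-1)-o(1)]$.

Our assumption says that $2\beta(L-1)<1$, so the drift per step is bounded above by a negative constant. Initially $D+\beta Q=O(n)$. Thus the process stops, or a degree exceeds $n^{3/4}$, after $O(n)$ steps in expectation. The initial degrees are $O(\sqrt n)$, and whp no vertex is a target more than $\log^2n$ times in $n\log n$ steps. So $\Tabs/n$ is tight, and in that many steps $M$ changes by $o(1)$ in probability.
\end{proof}

\section{Ages, degrees and cycles}\label{Ages}

We show that activity keeps the edges young, and that a graph with young edges has moderate degrees and few short cycles. In this section $C$ depends only on $L,C_0,c$.

\begin{lemma}[{\bf Rewiring into a small set}]\label{into}
Fix $s\in[1/n,1]$ and a time interval of length $a$. Wop, for all $S$ with $|S|\le sn$, the number of rewirings in this interval with target in $S$ is at most $Cn(sa+\sqrt s)$. If $s\le1/28$, then the number with both pivot and target in $S$ is at most $Cn(s^2a+\sqrt s)$.
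\end{lemma}

\begin{proof}
There are at most $(\e/s)^{sn}\le\exp(1.3n\sqrt s)$ sets $S$. So it suffices to bound $\log\E[\e^N]$ by the stated quantities, where $N$ is the count for a fixed $S$. The first count has rate at most $4ms$, which settles it.

For the second, put $\kappa=28s\le1$ and $U=N+\kappa\vol(S)$. When $(x,y)$ is rewired,
\[
\E[\e^{\Delta U}]-1\le-\tfrac\kappa2\,1_{\{y\in S\}}+14s\,1_{\{x\in S\}}+4\kappa s.
\]
The first two terms cancel when summed over the two orientations of an edge. Since $\vol(S)\le2m$, we get $\log\E[\e^N]\le2m\kappa+8m\kappa sa$.
\end{proof}

\begin{lemma}[{\bf Rewiring of prescribed edges}]\label{refresh}
Let $a\le n^{3/5}$ be such that $k:=10^{-5}ca\ge9$, and let $S_t=\{x\colon\deg_t(x)>k\}$. Let $F$ be a set of at least $n^{0.84}$ edges, chosen at time $t_0$. Wop, if $t_0+a/10<\sigma$, then at some time $t\in[t_0,t_0+a/10]$ at most $|F|/4+|S_t|+e_t(S_t)$ edges of $F$ have not been rewired since $t_0$.
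\end{lemma}

\begin{proof}
Let $F_x$ be the number of edges of $F$ at $x$ at time $t_0$. A \emph{link} is either an edge $yy'\in F$, with weight $1$, or a pair of distinct edges $xy,xy'\in F$, with weight $1/F_x$. In both cases $y\ne y'$ are its \emph{tips}. A link is \emph{intact} until one of its edges is rewired. The total weight is at most $2|F|$, the links containing a given edge weigh at most $3$, and the intact links with tip $y$ weigh at most $2\deg(y)$.

For an intact link put $\kappa=k+\deg(y)+\deg(y')$, $\ell=d(y)+d(y')\le\kappa$, $\chi=1_{\{\xi(y)\ne\xi(y')\}}$ and
\[
Z=\kappa^{-1/2}-\frac{3\chi}{4\beta}\,\kappa^{-3/2}\ \ge\ \tfrac34\kappa^{-1/2}.
\]
For other links put $Z=0$. The drift of $Z$ for an intact link has four contributions.
\begin{itemize}
\item Copying switches $\chi$ at rate $\beta\ell$. This gives at most $-\frac34\ell\kappa^{-3/2}+\frac32\chi\kappa^{-1/2}$.
\item If $\chi=1$, then the link contains a discordant edge and breaks at rate at least $2$. This gives at most $-\frac32\chi\kappa^{-1/2}$.
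\item The value of $\kappa$ drops by one at rate at most $\ell$. This gives at most $\frac34\ell\kappa^{-3/2}$.
\item A rise of $\kappa$ by one lowers $Z$ by at least $\frac14\kappa^{-3/2}$. By (A) and (C), at least $cn/2$ discordant edges avoid $y$, $y'$ and the neighbours of $y$. Each of them is rewired to $y$ at rate at least $2/n$. This gives at most $-\frac c4\kappa^{-3/2}$.
\end{itemize}
So the drift of $Z$ is at most $-\frac c4\kappa^{-3/2}$.

Let $Y$ be $\sqrt k$ times the weighted sum of the $Z$'s. Then $0\le Y\le2|F|$, and the bounds on the weights show that $Y$ changes by $O(1)$ at each jump. Let $W_t$ be the weight of the intact links with both tips outside $S_t$. These have $\kappa\le3k$, so \eqref{mart} gives
\[
\int_{t_0}^{t_0+a/10}W_t\,dt\le\frac{21k}{c}\big(2|F|+n^{4/5}\log^2n\big)\le\frac{63k}{c}|F|.
\]
Hence $W_t\le|F|/100$ for some $t$ in the interval.

At that time, at most $W_t$ intact edges avoid $S_t$, and at most $e_t(S_t)$ lie inside it. Let $n_x$ be the number of intact edges from $x\in S_t$ to $S_t^c$. By the Cauchy--Schwarz inequality,
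\[
W_t\ge\sum_{x\in S_t}\frac{n_x(n_x-1)}{2F_x}\ge\frac1{4|F|}\Big(\sum_{x\in S_t}(n_x-1)_+\Big)^2.
\]
So $\sum_xn_x\le|S_t|+|F|/5$, and the claim follows.
\end{proof}

\begin{proof}[$\rhd$ Proof of Proposition~{\rm\ref{key}(i)}]
We show that, for fixed $t<\sigma$ and $a\le n^{3/5}$, wop
\begin{equation}\label{improved}
\Old_t(a)\le0.95\Lambda(a),\qquad\vol_t(S)\le C_1n(|S|/n)^{1/8}\quad\text{for all }S.
\end{equation}
The grid argument, applied to both $t$ and $a$, then gives the claim.

The first bound is trivial unless $a_0/2\le a\le t$. Mark the ends that have age at least $0.9a$ at time $t_0=t-a/10$. Their number $N$ is at most $\Lambda(0.9a)\le1.03\Lambda(a)$, and $\Old_t(a)$ counts the marked ends that do not move by time $t$. We may assume that $N>0.95\Lambda(a)$. Let $F$ be the set of edges with a marked end, so that $|F|\ge N/2=\Omega(n^{0.85})$. We claim that, if $a_0$ is large, then wop
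\begin{equation}\label{heavy}
|S_u|+e_u(S_u)\le\Lambda(a)/10\le|F|/4\qquad\text{for all }u\in[t_0,t].
\end{equation}

Note that $|S_u|\le2m/k\le Cn/a$. If $10^4a>n^{3/5}$, then $e_u(S_u)\le|S_u|^2=O(n^{0.8})$, which suffices. Otherwise, an edge inside $S_u$ is of one of three kinds:
\begin{itemize}
\item both its ends have age at least $10^4a$;
\item it is an edge of $G_0$;
\item it was put in place during $[t-10^5a,t]$ by a rewiring with pivot and target in $S_u$.
\end{itemize}
By (B), (R1) and Lemma~\ref{into}, respectively,
\[
|S_u|+e_u(S_u)\le\tfrac12\Lambda(10^4a)+Cna^{-1/2}=\tfrac1{20}\Lambda(a)+Cna^{-1/2}.
\]
This proves \eqref{heavy}, and fixes $a_0$.

By Lemma~\ref{refresh}, at least $|F|/2\ge N/4$ edges of $F$ are rewired during $[t_0,t]$. The first rewiring of each moves a marked end with conditional probability at least $1/2$. By \eqref{mart}, at least $N/10$ marked ends move. Hence $\Old_t(a)\le0.9N\le0.95\Lambda(a)$.

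For the second bound, let $s=|S|/n$ and $a=s^{-1/2}$. An end at $S$ has age at least $a$, or was at $S$ at time $0$, or arrived during the last $a$ units of time. So $\vol_t(S)\le\Lambda(s^{-1/2})+Cn\sqrt s$. This gives \eqref{improved} for a suitable $C_1$.
\end{proof}

\begin{lemma}[{\bf Short cycles}]\label{cycles}
Fix $R$ and $\theta>0$. Wop, for all $t\le\sigma$, all cycles of $G_t$ of length at most $R$ can be destroyed by deleting $\theta n$ edges.
\end{lemma}

\begin{proof}
Fix large constants $a$ and $K$. Let $U_u$ be the graph of all pairs created by a rewiring during $(t-a,u]$, together with $G_0$ if $t\le a$. By (B), at most $\Lambda(a)$ edges of $G_t$ are not in $U_t$. Wop $U_t$ has at most $Can$ edges, so at most $Can/K$ vertices have degree larger than $K$ in $U_t$. By (C), these vertices have small volume in $G_t$ when $K$ is large compared to $a$. Delete both kinds of edges from $G_t$.

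A remaining cycle of length at most $R$ either lies in $G_0$, where (R2) applies, or was completed in $U$ by a rewiring at some time $u$. The target of that rewiring was joined to its pivot by a path of length less than $R$ through vertices of degree at most $K$ in $U_{u-}$. Each rewiring has probability $O(1/n)$ of doing this, so wop it happens at most $\log^2n$ times. Delete these edges as well.
\end{proof}

\section{Comparison with the static voter model}\label{Static}

\subsection{Walks on static graphs}

A \emph{walk} crosses each incident edge at rate $1$. Its generator is $-\Delta$, where $\Delta$ is the graph Laplacian, and its transition kernel $p_t$ is symmetric. In the \emph{static voter model} each vertex copies each neighbour at rate $1$. By duality \cite{L}, the opinions at time $K$ are the initial opinions found by coalescing walks run for time $K$.

Let $q(x,y)$ be the probability that independent walks from $x$ and $y$ never meet. For an edge $xy$, let $q^R(x,y)$ be the probability that they fail to meet before time $R$ and before one of them is at distance more than $R$ from the edge. This is a local quantity, and it decreases in $R$.

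We use local weak convergence from a uniform root \cite{AL}. Under (C) the degrees are uniformly integrable, so any sequence of graphs, with marks from a finite set, has a locally convergent subsequence \cite[Theorem 3.1]{BLS}. The limit $(T,o)$ satisfies the mass transport principle: for every invariant rule of sending mass, the expected mass sent by $o$ equals the expected mass received by $o$. We call $(T,o)$ a \emph{limit tree} if, in addition, for each $R$ the cycles of length at most $R$ can be destroyed by deleting $o(n)$ edges. Then $T$ is a tree.

In the finite graphs, a walk from a uniform vertex makes $2mt/n$ jumps on average by time $t$. So walks on $T$ do not explode. It follows that $q^R\downarrow q$, and that quantities defined by walks run for a bounded or an exponential time pass to the limit.

\begin{lemma}[{\bf Escape of ancestral lines}]\label{trees}
Let $(T,o)$ be a limit tree.
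\begin{itemize}
\item[{\rm(a)}] Almost surely, if $T$ has at most two ends (or is finite), then $q=0$ on all its edges.
\item[{\rm(b)}] If $\E[\deg(o)]=L$, then $\E\sum_{y\sim o}q(o,y)\ge L-2$ and $\prob(|T|=\infty)\ge g_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Two walks from $o$ separate for the last time at most once, so
\[
\int_0^\infty\sum_xp_t(o,x)^2\,2\sum_{y\sim x}q(x,y)\,dt\le1.
\]
By mass transport, $\E[\sum_{y\sim o}q(o,y)\int_0^\infty p_{2t}(o,o)\,dt]\le\frac12$. A tree with at most two ends is recurrent, so the integral is infinite on such trees.

(b) On the finite graph, let $\varphi(x,y)=\E[\e^{-2\lambda\tau}]$, where $\tau$ is the meeting time of the two walks, and let $\Gamma=(\lambda+\Delta)^{-1}$. The function $\varphi$ is symmetric and equals $1$ on the diagonal. Off the diagonal it is annihilated by $2\lambda+\Delta_x+\Delta_y$. Therefore
\[
\lambda n+\sum_x\sum_{y\sim x}[1-\varphi(x,y)]=\sum_y\big\langle\varphi(\cdot,y),(\lambda+\Delta)\varphi(\cdot,y)\big\rangle\ge\sum_y\frac1{\Gamma(y,y)},
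\]
where the last step is the Cauchy--Schwarz inequality. Put $r(x,y)=\Gamma(x,x)+\Gamma(y,y)-2\Gamma(x,y)$. The sum of $r$ over the edges is $\mathrm{Tr}(\Gamma\Delta)\le n$. In the limit we obtain
\[
\lambda+\E\sum_{y\sim o}[1-\varphi(o,y)]\ge\E\frac1{\Gamma(o,o)},\qquad\E\sum_{y\sim o}[1-r(o,y)]\ge L-2.
\]
Delete the edge $oy$ from $T$, and let $\gamma_y'$ and $\gamma_y$ be the diagonal values of the resulting Green function at $o$ and at $y$. The series and parallel laws give
\[
\frac1{\Gamma(o,o)}=\lambda+\sum_{y\sim o}\frac1{1+\gamma_y},\qquad1-r(o,y)=\frac1{1+\gamma_y+\gamma_y'}.
\]
Hence $\E[1/\Gamma(o,o)]\ge L-2$, and we let $\lambda\downarrow0$.

Finally, finite trees have mean degree less than $2$. So (C) gives $L-2\le\E[\deg(o);|T|=\infty]\le2C_1\prob(|T|=\infty)^{1/8}$.
\end{proof}

The \emph{sides} of a bridge are the two components into which its deletion splits its component.

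\begin{lemma}[{\bf Bridges with a side of intermediate size}]\label{bridges}
For every $\theta>0$ there are $R$ and $s_1$ such that for every $s$ there is a $\theta'>0$ with the following property. Let $H$ satisfy {\rm(C)}, and suppose that its cycles of length at most $2s$ can be destroyed by deleting $\theta'n$ edges. Then at most $\theta n$ edges of $H$ have $q^R>\theta$ and are bridges for which either one side has size in $(s_1,s)$ or both sides have size less than $s$. The same holds for all larger $R$.
\end{lemma}

\begin{proof}
Suppose not. For every $i$ there is then a counterexample $H_i$ with $R=s_1=i$, some $s=s^{(i)}>i$, and $\theta'=1/(is^{(i)})$. Mark the offending edges. Colour all their sides of size less than $s^{(i)}$.

Two sides in the same component are nested, are disjoint, or cover that component. So, apart from at most $2n/i$ vertices, the coloured set is a disjoint union of trees, each joined to the rest of the graph by at most one edge. Root each tree at that edge if there is one.

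Suppose that a vertex of such a tree starts three disjoint paths of length $\ell$. Then it has two children with at least $\ell$ vertices in each of their subtrees. A rooted tree with $N$ vertices has at most $N/\ell$ vertices of this kind.

Pass to a limit tree $T$ with marks and colours. Call a vertex a \emph{branch point} if it starts three disjoint rays. By the above, no coloured vertex is a branch point. Marked edges have positive density and satisfy $q\ge\theta$. For each of them, either all of $T$ is coloured, or one side is infinite and coloured.

In the first case $T$ has no branch points. The same is true in the second case. Otherwise all vertices of the infinite side would have the same nearest branch points, and the rule that sends a unit mass from each vertex to its nearest branch points, in equal shares, would contradict the mass transport principle. So $T$ has at most two ends, which contradicts Lemma~\ref{trees}(a).
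\end{proof}

\subsection{The dynamics on a short time scale}

A \emph{test function} $\phi(G,\xi,v)$ is a bounded function that, for some $R$, vanishes if a vertex within distance $R$ of $v$ has degree larger than $R$, and otherwise depends only on the ball of radius $R$ around $v$ with its opinions. Put $\Phi(G,\xi)=\sum_v\phi(G,\xi,v)$. Let $P^G_K$ be the semigroup of the static voter model on $G$.

\begin{lemma}[{\bf Static approximation}]\label{compare}
Fix $\phi$ and $K$, and put $r=K/\beta$. There is a $C_{\phi,K}$ such that wop, for all $t\in[r,\sigma]$,
\[
\big|\Phi(G_t,\xi_t)-\big(P_K^{G_{t-r}}\Phi(G_{t-r},\cdot)\big)(\xi_{t-r})\big|\le C_{\phi,K}\,n/\beta.
\]
\end{lemma}

\begin{proof}
Write $G=G_{t-r}$. Changing one opinion or one edge changes $\Phi$ by at most some $C_\phi$. Since $p_u$ is doubly stochastic, duality shows that changing one opinion also changes $P^G_u\Phi(G,\cdot)$ by at most $C_\phi$.

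Consider $Y_u=(P^G_{\beta(t-u)}\Phi(G,\cdot))(\xi_u)$ for $u\in[t-r,t]$. Only the edges in which $G_u$ and $G$ differ contribute to its drift, and wop there are at most $6mr$ of them. So the integrated drift is at most $12C_\phi\beta mr^2$ in absolute value. Replacing $G$ by $G_t$ in $Y_t$ costs at most $6C_\phi mr$. Now apply \eqref{mart}.
\end{proof}

In the static model at time $R$, an edge is discordant with probability at most $q^R$. Apply Lemma~\ref{compare} with $K=R$, and truncate the degrees by means of (C). For fixed $R,\theta$ and large $\beta$ we find that wop
\begin{equation}\label{quiet}
\#\{\text{discordant edges of }G_t\text{ with }q^R\le\theta\}\le\theta(m+n),\qquad t\in[R/\beta,\sigma].
\end{equation}

\section{Connectivity of the large components}\label{Conn}

We now use the uniform targets. The difficulty is that edges are removed as fast as they are added. Lemma~\ref{bridges} and \eqref{quiet} show that almost all removals are harmless.

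\begin{lemma}[{\bf Preservation of robust connectivity}]\label{connect}
For every $\eta>0$ there are $J$ and $\vep>0$ such that, for all sufficiently large $\beta$, wop $G_t$ is $(\eta,J,\vep)$-connected for all $t\le\sigma$.
\end{lemma}

\begin{proof}
Here $C$ depends only on $L,c,C_1$. Choose $K$ large and put $\theta=K^{-2}$. Take $R,s_1$ from Lemma~\ref{bridges}, with $R$ so large that at most $\theta n$ edges have an endpoint of degree larger than $R$. Then choose $\tau$ small, and put $s=K/\tau$, $J=2s$ and $\vep=\theta\tau$. For $t\le\tau$ the claim follows from (R3) and stability when $\tau$ is small. So let $t>\tau$, and condition on the past up to time $t-\tau$. Write $G=G_{t-\tau}$.

Give each edge an independent Poisson clock of rate $2$. When the clock of a discordant edge rings, its pivot and target are drawn with fresh randomness. Wop there are at most $C\tau n$ rings during $(t-\tau,t]$, and at most $C\tau^2n$ of them belong to edges that ring more than once.

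\medskip\noindent
{\bf 1. Deleted edges.} Call an edge of $G$ \emph{active} if $q^R>\theta$ and both its endpoints have degree at most $R$. Call an active edge \emph{deleted} if it rings, whether or not it is rewired. Let $H$ be $G$ without the deleted edges. A component of $H$ is \emph{large} if it has at least $s$ vertices. It is a \emph{piece} if it has at most $s_1$ vertices and is incident to exactly one deleted edge. A deleted edge is \emph{regular} if one endpoint lies in a large component and the other lies in a large component or in a piece.

Active edges are deleted independently with probability $p=1-\e^{-2\tau}$. So the expected number of irregular deleted edges is $p/(1-p)$ times the expected number of active edges of $H$ that would be irregular if they were deleted. Such an edge is counted in Lemma~\ref{bridges} for $H$, or lies on a cycle of length at most $s$, or lies within distance $R+s_1$ of a deleted edge. By Lemma~\ref{cycles}, and because small sets have small neighbourhoods, the expected number of these is at most $C\theta n$ when $\tau$ is small.

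Changing the status of one edge changes the number of irregular deleted edges by $O(1)$, since it affects only the active edges at a bounded number of components of size less than $s$. By McDiarmid's inequality, wop at most $C\theta\tau n$ deleted edges are irregular. The pieces contain at most $Cs_1\tau n$ vertices in total.

\medskip\noindent
{\bf 2. Exceptional edges.} Let $A\subset V$ be any set that is joined to $A^c$ by at most $\vep n$ edges of $G_t$. Call an edge \emph{exceptional} if
\begin{itemize}
\item[(a)] it is an irregular deleted edge, or rings more than once; or
\item[(b)] it is rewired to a target in a piece; or
\item[(c)] it is not active but is rewired; or
\item[(d)] it joins $A$ to $A^c$ at time $t$.
\end{itemize}
The pieces are determined by the clocks, so wop there are at most $Cs_1\tau^2n$ edges of type (b). For type (c), consider the inactive edges that have not yet been rewired. At any time, all but $C\theta n$ of them have $q^R\le\theta$ in the current graph, again because small sets have small neighbourhoods. By \eqref{quiet}, wop at most $C\theta\tau n$ of them are rewired when $\beta$ is large. Thus there are at most $C\theta\tau n$ exceptional edges. By (A), wop at least $c\tau n$ edges are rewired and are not exceptional.

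\medskip\noindent
{\bf 3. Clusters.} Give each vertex of a large component weight $1$. For each deleted edge incident to such a vertex, place there a \emph{token} of weight $1/\tau$. Partition the vertices and tokens of each large component into \emph{clusters} of weight in $[s,3s]$, such that each cluster lies on a subtree of $H$ and these subtrees are edge-disjoint.

To do this, take a rooted spanning tree and a lowest vertex whose subtree has weight at least $s$. Collect subtrees of its children, its tokens and its own weight until the weight reaches $s$. Remove what has been collected, keeping the vertex as a connector, and repeat. Add the remainder to the last cluster.

There are at most $C\tau n/K$ clusters, each with at most $3s$ vertices and $3K$ tokens. They are determined by $G$ and the clocks. By Lemma~\ref{cycles}, the components of $H$ that are not large carry at most $n+o(n)$ edges. Since $L>2$, (C) shows that the clusters contain at least $n/C$ vertices.

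For a union of clusters $Z$, let $|Z|$ be its number of vertices, and let $N(Z)$ be the number of its tokens whose edge is rewired at its first ring. Let $N(Z,Y)$ count those among them for which the vertex of the token is the pivot and the target lies in $Y\subset V$. Condition on the clocks and reveal pivots and targets in chronological order. By Azuma's inequality and a union bound, wop
\begin{equation}\label{azuma}
\Big|N(Z,Y)-\frac{N(Z)\,|Y|}{2n}\Big|\le\frac{C\tau n}{\sqrt\kappa},\qquad\kappa\in\{K^{1/4},K\},
\end{equation}
for all unions of clusters $Z$ and all unions $Y$ of clusters and of components of $H$ of size in $[\kappa/\tau,s)$. Indeed, there are at most $C\tau n$ rings and at most $2^{C\tau n/\kappa}$ pairs $(Z,Y)$. The events used so far do not depend on $A$.

\medskip\noindent
{\bf 4. The large components.} Call a cluster \emph{spoiled} if its subtree contains an exceptional edge. The spoiled clusters contain at most $Cn/K$ vertices and $C\tau n/K$ tokens. Every other cluster lies within $A$ or within $A^c$. Let $Z$ and $Z'$ be the two corresponding unions. Every edge counted by $N(Z,Z')$ or $N(Z',Z)$ is exceptional. So \eqref{azuma} with $\kappa=K$ gives
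\[
N(Z)\,|Z'|+N(Z')\,|Z|\le C\tau n^2/\sqrt K.
\]
Moreover, $N(Z)+N(Z')\ge c\tau n/2$ and $|Z|+|Z'|\ge n/C$. After exchanging $A$ and $A^c$ if necessary, we may assume that $N(Z')\ge c\tau n/4$. It follows successively that
\begin{equation}\label{minor}
|Z|\le Cn/\sqrt K,\qquad|Z'|\ge n/C,\qquad N(Z)\le C\tau n/\sqrt K.
\end{equation}

\medskip\noindent
{\bf 5. The other components.} Call a component of $H$ that is not large \emph{spoiled} if it contains an endpoint, at time $t-\tau$ or $t$, of an exceptional edge. Also call it spoiled if it contains the target of a rewiring whose pivot lies in a piece with such an endpoint and whose edge is not exceptional. The spoiled components contain at most $C\theta\tau ns\le Cn/K$ vertices.

Let $I$ be a component of $H$ that meets $A$ and is not large, not spoiled and not a piece. Then $I\subset A$, and no deleted edge is incident to $I$. The edges of $G_t$ that leave $I$ are therefore non-exceptional rewired edges, with target in $I$ and pivot in a piece or in a large component. There are three cases.
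\begin{itemize}
\item \emph{$|I|\ge K^{1/4}/\tau$.} Let $Y$ be the union of all such $I$. Every edge counted by $N(Z',Y)$ is exceptional. So \eqref{azuma} with $\kappa=K^{1/4}$ gives $|Y|\le CK^{-1/8}n$.
\item \emph{$|I|<K^{1/4}/\tau$, and one of the pivots lies in a large component.} This pivot is in $A$, so its token is in $Z$ or in a spoiled cluster. By \eqref{minor}, such $I$ contain at most $CK^{-1/4}n$ vertices in total.
\item \emph{All pivots lie in pieces.} No other edge of $G_t$ leaves these pieces, so the component of $I$ in $G_t$ consists of $I$ and pieces. If it has more than $2s$ vertices, then most of them are in pieces. Such $I$ contain at most $Cs_1\tau n$ vertices in total.
\end{itemize}
Altogether $A$ contains at most $C(K^{-1/8}+s_1\tau)n$ vertices that lie in components of $G_t$ larger than $J$. This is at most $\eta n$ when $K$ is large and $\tau$ is small.
\end{proof}

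\section{Proof of the main proposition}\label{Proof}

It remains to prove Proposition~\ref{key}(ii). Suppose that it fails for a sequence $\beta_k\to\infty$. Consider the following countable list of estimates:
\begin{itemize}
\item Proposition~\ref{key}(i) and Lemma~\ref{start};
\item Lemmas~\ref{cycles} and~\ref{connect}, with rational parameters;
\item Lemma~\ref{compare}, with integer $K$ and indicator test functions;
\item \eqref{mart} for $nM$, $n\rho_j$, $nB_j$ on all intervals of a given integer length.
\end{itemize}
Each holds whp when $\beta$ is large. By a diagonal argument we can choose $n_k\to\infty$ and one trajectory for each $k$, such that
\begin{equation}\label{fail}
D_{\sigma_k}<cn_k,
\end{equation}
and such that each estimate in the list holds for all large $k$. In particular $\sigma_k\ge t_*$. From here on the argument is deterministic, and limits are taken along subsequences of $k$.

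Let $q(v,x,y)\le q(x,y)$ be the probability that no two of three independent walks from $v,x,y$ ever meet.

\begin{lemma}[{\bf Local equilibrium}]\label{equil}
Let $t_k\le\sigma_k$ with $\liminf t_k>0$, and let $(T,o,\xi)$ be a local limit of $(G_{t_k},\xi_{t_k})$. If $T$ is finite, then $\xi$ is constant. If $T$ is infinite, then, with $\mu=\E[\xi(o)\mid|T|=\infty]$,
\begin{align}
\prob\big(\xi(x)\ne\xi(y)\mid T\big)&=\tfrac12(1-\mu^2)\,q(x,y),\label{two}\\
\E\big[\xi(v)1_{\{\xi(x)\ne\xi(y)\}}\mid T\big]&=\tfrac12\mu(1-\mu^2)\,q(v,x,y).\label{three}
\end{align}
\end{lemma}

\begin{proof}
By Lemma~\ref{cycles}, $T$ is a limit tree. For each integer $K$, let $(T,o,\xi^K)$ be a local limit of the states at the times $t_k-K/\beta_k$. By Lemma~\ref{compare}, $(T,o,\xi)$ has the law obtained by running the static voter model for time $K$ from $\xi^K$. Letting $K\to\infty$ settles the case of finite $T$. By mass transport, $\E[\xi^K(o)\mid|T|=\infty]=\mu$ for every $K$.

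On the finite graph at time $t_k-K/\beta_k$, let $f$ be $p_{K'}$ applied to the opinions. By the spectral theorem, $\langle f,\Delta f\rangle\le n/K'$. Hence the sum of $|f(x)-f(y)|$ over the edges is at most $\sqrt{mn/K'}$. This sum is the integral over $u$ of the number of edges leaving $\{f>u\}$.

Let $\eta,J,\vep$ be as in Lemma~\ref{connect}. The levels $u$ for which both $\{f>u\}$ and $\{f\le u\}$ contain more than $\eta n$ vertices in components larger than $J$ form an interval. Its length is at most $C/(\vep\sqrt{K'})$. So $f$ lies in an interval of this length at all but $2\eta n$ of the vertices in such components. Since $\eta$ is arbitrary and $\prob(|T|=\infty)\ge g_0$, we conclude that
\begin{equation}\label{flat}
\lim_{K'\to\infty}\sup_K\E\big[|(p_{K'}\xi^K)(o)-\mu|;\,|T|=\infty\big]=0.
\end{equation}

Now compute the expectation of a product of opinions near $o$ by duality, with $K=K_1+K'$. The probability of a coalescence after time $K_1$ tends to $0$ as $K_1\to\infty$. So we may let the lines that are present at time $K_1$ continue independently. A line at position $X$ then contributes $(p_{K'}\xi^K)(X)$ if it carries an odd number of factors, and $1$ otherwise. By \eqref{flat} and mass transport, the former is close to $\mu$ in probability when $K'$ is large, uniformly in $K_1$. Thus, given an infinite $T$,
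\begin{gather*}
\E[\xi(v)]=\mu,\qquad\E[\xi(x)\xi(y)]=1-(1-\mu^2)\,q(x,y),\\
\E[\xi(v)\xi(x)\xi(y)]=\mu-(\mu-\mu^3)\,q(v,x,y).
\end{gather*}
These identities give \eqref{two} and \eqref{three}.
\end{proof}

\begin{proof}[$\rhd$ Proof of Proposition~{\rm\ref{key}(ii)}]
Fix $w$ with $2\e^{-cw}\le g_0/4$. Consider the time window of length $\min\{w,\sigma_k\}$ that ends at $\sigma_k$, and shift it to start at $0$. We may assume that its length converges to some $w_*>0$.

\medskip\noindent
{\bf 1. Limit paths.} The drifts of $\rho_j$ and $B_j$ come from rewiring only, so they are bounded uniformly in $k$. By \eqref{mart}, we may assume that $\rho_j$ and $B_j$ converge uniformly to Lipschitz functions on $[0,w_*]$, and that $M$ converges to a constant with $|M|\le\delta$. We keep the same symbols for the limits. Either $w_*=w$, or the windows start at time $0$, in which case $B_j(0)=0$ for all $j$ by (R4).

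With $\eta,J$ as in Lemma~\ref{connect}, we have $\sum_{j>J}\rho_j(t)\le2\eta$ for all $t$. Otherwise the finite components larger than $J$ could be divided into two groups with more than $\eta n$ vertices each. Hence the series in
\begin{equation}\label{mu}
g(t)=1-\sum_j\rho_j(t),\qquad g(t)\mu(t)=M-\sum_jB_j(t)
\end{equation}
converge uniformly. By Lemma~\ref{trees}(b), $g\ge g_0$, so $\mu$ is continuous. For $t>0$, $\mu(t)$ is the constant in Lemma~\ref{equil} for every local limit at time $t$.

\medskip\noindent
{\bf 2. Limit equations.} Put $h=2D/n$, which is asymptotically the rate at which a given vertex is a target. Let $na_i$ be the number of ordered discordant pairs $(x,y)$ that are bridges for which the side of $x$ has size $i$. Let $nb_i$ be the sum, over these pairs, of the total opinion on that side. Pass to weak limits in time.

By Lemma~\ref{equil}, only infinite trees contain discordant edges, and an edge of an infinite tree has at most one finite side. Together with (A), \eqref{two} and \eqref{three}, this gives, for almost every $t$,
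\begin{equation}\label{sign}
2c\le h\le L,\qquad\sum_ia_i\le\frac h2,\qquad b_i=\kappa_i\,\mu\,i\,a_i\quad\text{for some }\kappa_i\in[0,1].
\end{equation}
A component of size $j$ disappears when it is targeted. It appears when a side of size $j$ is dropped, or when a side of size $i<j$ that contains the pivot is attached to a component of size $j-i$. All other contributions vanish in the limit. Therefore
\begin{align*}
\rho_j'&=-hj\rho_j+\sum_{i<j}a_i(j-i)\rho_{j-i}+\Big[ja_j+\sum_{i<j}ia_i\rho_{j-i}\Big],\\
B_j'&=-hjB_j+\sum_{i<j}a_i(j-i)B_{j-i}+\Big[b_j+\sum_{i<j}b_i\rho_{j-i}\Big].
\end{align*}
By \eqref{sign}, the second bracket equals the first one multiplied by a number between $0$ and $\mu$. The first bracket is at most $jL$.

\medskip\noindent
{\bf 3. Contraction.} Choose $J_0$ with $\sum_{j>J_0}\rho_j\le g_0/2$ for all $t$. For $\zeta>0$ put
\[
u_j^\pm=\pm B_j-\zeta\rho_j1_{\{j>J_0\}},\qquad W_\pm=\sum_j(u_j^\pm)_+.
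\]
On an interval where $\pm\mu\le\zeta$, the limit equations give
\[
(u_j^\pm)'\le-hj\,u_j^\pm+\sum_{i<j}a_i(j-i)\,u^\pm_{j-i}+\zeta jL\,1_{\{j\le J_0\}}.
\]
Sum the positive parts over $j\le N$, use that $h-\sum_ia_i\ge c$, and let $N\to\infty$. With $C_2=LJ_0^2/c$, we find that $\e^{ct}(W_\pm-C_2\zeta)$ is non-increasing on such an interval.

Put $U=\max\{W_+-M/2,\ W_-+M/2\}$. By \eqref{mu} and the choice of $J_0$,
\[
\big|(W_+-M/2)-(W_-+M/2)+g\mu\big|\le\zeta g_0/2.
\]
Near a time at which $\mu\ge\zeta$, the maximum is therefore attained by the second term, and the monotonicity applies to $W_-$. The case $\mu\le-\zeta$ is symmetric. Near a time at which $|\mu|<\zeta$, the monotonicity applies to both terms. Hence
\[
t\mapsto\e^{ct}\big(U-|M|/2-C_2\zeta\big)
\]
is non-increasing near every time, and so on all of $[0,w_*]$. We have $\sum_j|B_j|\le2U+\zeta$ and $U(0)-|M|/2\le\sum_j|B_j(0)|$. Letting $\zeta\downarrow0$, we obtain
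\[
\sum_j|B_j(w_*)|\le|M|+2\e^{-cw_*}\sum_j|B_j(0)|\le\delta+g_0/4.
\]

\medskip\noindent
{\bf 4. Conclusion.} By \eqref{mu} and \eqref{g0}, $|\mu(w_*)|\le(2\delta+g_0/4)/g_0=1/2$. Take a local limit at the times $\sigma_k$. By \eqref{two} and Lemma~\ref{trees},
\[
\lim_k\frac{D_{\sigma_k}}{n_k}=\frac{1-\mu(w_*)^2}{4}\,\E\sum_{y\sim o}q(o,y)\ge\frac{3(L-2)}{16}>c.
\]
This contradicts \eqref{fail}.
\end{proof}

\end{document}
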